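\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Spheres and other boundaries with sectional curvature at most one and arbitrarily small volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\maketitle

\section{Introduction}

The Gauss--Bonnet theorem implies that a metric on $S^2$ with curvature at most $1$ has area at least $4\pi$. There are similar bounds on $S^{2m}$ when the curvature is also bounded below. If $0<\sec\le 1$, Klingenberg's injectivity radius estimate \cite{klingenberg} shows that the volume is at least that of the unit sphere. If $|\sec|\le 1$, the Chern--Gauss--Bonnet formula keeps it away from zero. Does the upper curvature bound suffice by itself? This is the intrinsic form of the question of Burago and Petrunin on the volume enclosed by a sphere of bounded curvature.

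We show that it does not suffice, for spheres or for a much larger class of manifolds. Say that a closed connected manifold $M$ \emph{bounds} if it is the boundary of a compact manifold, which is required to be orientable when $M$ is. On every $M$ of dimension $n\ge 3$ that bounds, we construct a family of smooth metrics, indexed by $0<\lambda\le 1$, with
\[
\sec\le 1,\qquad \diam\le C,\qquad \vol\le C\lambda ,
\]
where $C$ does not depend on $\lambda$.

By the work of Thom and Wall \cite{thom,wall}, $M$ bounds exactly when its Stiefel--Whitney numbers vanish and, if it is orientable, so do its Pontryagin numbers. The result therefore covers all standard and exotic spheres of dimension at least $3$, all orientable $4$-manifolds of signature zero, and all orientable manifolds of dimensions $6$ and $7$. The Euler characteristic plays no role. We do not settle the question for manifolds that do not bound, such as $\mathbb{CP}^2$; see Remark~\ref{rem:limit}.

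The construction follows the plan of Bolan's solution \cite{bolan} of the Burago--Petrunin problem. His body consists of sheets that can be made arbitrarily thin, a junction where sheets meet, and two corks that cancel the two handles this creates. In $\R^3$ the junction and the corks must have some volume. Our manifolds have the same three kinds of parts, with thin sheets replaced by regions fibered in short circles. With only an upper curvature bound, the junction and the corks can be shrunk as well.

Most of the work is topological. In Sections~\ref{sec:fishbowl} and~\ref{sec:surgery} we find the required decomposition on $S^n$ and carry it through surgeries. The metrics appear in Sections~\ref{sec:cork} and~\ref{sec:final}. Two technical arguments are left to the Appendix.

\subsection{History}

Pestov and Ionin \cite{pestov} proved that a simple closed plane curve of curvature at most $1$ surrounds a unit disk. Lagunov's fishbowl shows that this fails for surfaces in $\R^3$ (see \cite{petruninzamora}). Petrunin and Matveev turned the fishbowl into a genus two surface enclosing less volume than the unit ball. Following suggestions of Petrunin and Qiu, Bolan \cite{bolan} and Qiu \cite{qiu} then reached genus zero by inserting two corks.

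On the intrinsic side, Berger's metrics collapse the odd-dimensional spheres with $|\sec|\le 1$. Cheeger and Gromov \cite{cheegergromov} developed this into a general theory, but such a collapse forces the Euler characteristic to vanish. Collapse under an upper bound alone goes back to the metrics on $S^3$ with $\sec\le 1$ and small diameter announced by Gromov \cite{gromovflat} and worked out by Buser and Gromoll \cite{busergromoll}. Bavard \cite{bavard} extended their construction to other $3$-manifolds, and we claim nothing new for $n=3$.

We have not found the volume question for even-dimensional spheres answered in the literature. For $S^4$ alone, one should also be able to argue from Ivan\v{s}i\'c's hyperbolic structure on a complement of tori \cite{ivansic}, by shrinking it and filling in the cusps. That route depends on a special four-dimensional example.

Several of our tools are borrowed. The decompositions we use are modeled on maps with fold singularities and circle fibers, which appear in the theory of shadows of $3$-manifolds \cite{costantinothurston}. Cone angles larger than $2\pi$ are smoothed as in \cite{gromovthurston}. Passing from one manifold to a whole cobordism class by surgery is familiar from positive scalar curvature \cite{gromovlawson}. We also use one result from the $h$-principle, stated in Section~\ref{sec:surgery}.

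\section{An intrinsic fishbowl}
\label{sec:fishbowl}

Throughout, $n\ge 3$, everything is smooth, and $D^2$ is a disk in $\mathbb C$ with coordinate $w$.

A \emph{threading} of a closed $n$-manifold $M$ consists of two disjoint closed submanifolds of codimension two, the \emph{junction} $J$ and the \emph{core} $Z$; a partition of $M\setminus Z$ into compact connected sets called \emph{threads}; and a family of \emph{charts}. We require the following.
\begin{itemize}
\item[(T1)] A chart is a proper map $f\colon U\to V$, where $U$ is an open union of threads and $V\subset\R^{n-1}$ is open. It is a submersion off $J$, and the components of its level sets are threads. Every thread lies in a chart. Any two charts containing a thread differ, near that thread, by a local diffeomorphism of $\R^{n-1}$. The resulting foliation of $M\setminus(J\cup Z)$ by curves is oriented.

\item[(T2)] $J$ has a tubular neighborhood $J\times D^2$ with coordinates $(z,w)$. Near each point of $J$, every chart is the map $(z,w)\mapsto(z,\re w^2)$ followed by a local diffeomorphism. The function $\im w^2$ increases along the threads.

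\item[(T3)] $Z$ is a disjoint union of copies of $S^1\times S^{n-3}$ and has a tubular neighborhood $Z\times D^2$, the union of the \emph{corks}. Here the threads are the circles $\{z\}\times\{|w|=\rho\}$, oriented by $\arg w$, and $(z,|w|)$ locally gives charts.

\item[(T4)] By (T2), a thread $\Gamma$ meets $J$ in finitely many points $p_1,\dots,p_k$, and a chart $f$ maps a neighborhood of $p_i$ in $J$ onto a hypersurface $H_i$ through $f(\Gamma)$. We require the normals of $H_1,\dots,H_k$ at $f(\Gamma)$ to be linearly independent.
\end{itemize}
We call the $H_i$ the \emph{branches} of $\Gamma$, and $k$ its \emph{depth}. A thread of depth $0$ is a circle, and any other thread is a finite graph with four-valent vertices.

Since a chart $f$ is proper, the components containing $\Gamma$ of the preimages of small balls about $f(\Gamma)$ form a basis of neighborhoods of $\Gamma$. We count the restrictions of $f$ to these sets as charts too.

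New threadings will come from a single operation. Let $M_1$ and $M_2$ be threaded. Let $\hat A$ be an $(n-1)$-manifold without boundary, and let $A\subset\hat A$ be a compact domain with smooth boundary. Suppose that:
\begin{itemize}
\item the box $\hat A\times(-1,1)$ is embedded in each $M_i\setminus(J_i\cup Z_i)$, with each $\{a\}\times(-1,1)$ a positively oriented arc of a thread;
\item in $M_2$, the box lies in an open set $\hat A\times S^1$ whose threads are the circles $\{a\}\times S^1$, all of depth $0$.
\end{itemize}
We identify $\hat A$ with $\hat A\times\{0\}$. Cut both manifolds along the \emph{slit} $A$, and glue the upper side of each cut to the lower side of the other. Call the result $M_1\bowtie_A M_2$. Up to diffeomorphism, it is obtained by deleting the interior of $A\times[-\frac12,\frac12]$ from both manifolds and identifying the boundaries by $(a,s)\mapsto(a,-s)$.

\begin{lemma}
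\label{lem:glue}
After an arbitrarily small perturbation of $A$, the manifold $M_1\bowtie_A M_2$ has a threading with junction $J_1\cup J_2\cup\partial A$ and core $Z_1\cup Z_2$.
\end{lemma}

\begin{proof}
Let $(z,y)$ be collar coordinates around $\partial A$ in $\hat A$, and let $s$ be the last coordinate of the box. Near $\partial A$, the new manifold is the double cover of the box branched along $\partial A$. It has coordinates $(z,w)$ with $w^2=y+is$.

We keep the threads that miss the slit, together with small charts around them. Any other thread $\Gamma$ of $M_1$ meets the slit in finitely many points $a_1,\dots,a_r$. The gluing merges it with the circles $\{a_j\}\times S^1\subset M_2$ into one new thread. Such a circle is spliced into $\Gamma$ if $a_j$ is interior to $A$, and is attached at a new vertex if $a_j\in\partial A$.

Choose a chart $f\colon U\to V$ around $\Gamma$ so small that $U$ meets the slit only within disjoint disks $\Delta_j\subset\hat A\cap U$ about the $a_j$, each mapped diffeomorphically onto $V$. Extend $f$ to $\Delta_j\times S^1\subset M_2$ by $f(a,\theta)=f(a)$. The two definitions agree across the slit. They give a proper map whose level sets have the new threads as components, and near $\partial A$ this map has the form required by (T2). All charts are extended by the same rule, so any two still differ near a thread by a local diffeomorphism. Thus (T1)--(T3) hold once the tubular neighborhoods are shrunk to miss the slit.

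The branches of the new thread are those of $\Gamma$, together with $f(\partial A\cap\Delta_j)$ for each $a_j\in\partial A$. They satisfy (T4) when $\partial A$ is generic, by the transversality argument in Appendix~\ref{app:generic}.
\end{proof}

One case of the operation will be used repeatedly. For $0\le j\le n-2$, the \emph{standard} copy of $S^j\times D^{n-1-j}$ in $\R^{n-1}$ is a tubular neighborhood of the round sphere $S^j\subset\R^{j+1}$, with its usual framing. Suppose that $M_2=S^n$ and that the slit is this standard copy, lying in a hyperplane of a coordinate ball. Its complement in $S^n$ is an open $D^{j+1}\times S^{n-1-j}$. Hence
\begin{equation}
\label{eq:surgery}
M_1\bowtie_A S^n \text{ is the surgery of $M_1$ along } A\times[-\tfrac12,\tfrac12]\cong S^j\times D^{n-j}.
\end{equation}

We can now thread the sphere. As in \cite{bolan}, we use a junction with two handles and cancel each of them with a cork.

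\begin{lemma}
\label{lem:sphere}
The standard sphere $S^n$ has a threading.
\end{lemma}

\begin{proof}
Let $B=S^1\times D^{n-2}$ and
\[
Q=\partial(B\times D^2)=(B\times S^1)\cup(\partial B\times D^2)\cong S^1\times S^{n-1}.
\]
The orbits of the rotation of $D^2$ thread $Q$, with empty junction and with core $\partial B=S^1\times S^{n-3}$. Take two copies $Q_1$ and $Q_2$.

Let $A$ be the boundary connected sum, along a disk $\Delta$, of two copies $A_1,A_2$ of $S^1\times D^{n-2}$. Embed $A$ in the interior of the first copy of $B$ so that $A_1$ is a tubular neighborhood of the central circle, while $A_2$ is standard inside a ball $b_1$ with $\partial b_1\cap A=\Delta$. Embed $A$ in the second copy with the roles of $A_1$ and $A_2$ exchanged, using a ball $b_2$. By Lemma~\ref{lem:glue}, $Q_1\bowtie_A Q_2$ is threaded.

To identify this manifold, thicken $b_i$ along the threads to an $n$-ball in $Q_i$. The boundary spheres of these two balls are cut along $\Delta$ and glued crosswise into a single $(n-1)$-sphere. This sphere exhibits a connected sum
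\[
Q_1\bowtie_A Q_2\cong(Q_1\bowtie_{A_1}S^n)\,\#\,(S^n\bowtie_{A_2}Q_2).
\]
By \eqref{eq:surgery}, each summand is a surgery of $S^1\times S^{n-1}$ along $S^1\times\{\mathrm{pt}\}$. Any two framings of this circle are related by a diffeomorphism that acts orthogonally on the spheres $\{\mathrm{pt}\}\times S^{n-1}$. So each summand is $S^n$.
\end{proof}

\begin{remark}
For $n=4$ the junction is a surface of genus two, and there are exactly two corks, each a copy of $T^2\times D^2$.
\end{remark}

\section{Surgery across the threads}
\label{sec:surgery}

To perform a surgery using Lemma~\ref{lem:glue}, we must move the surgery sphere off $J\cup Z$ and into a hypersurface transverse to the threads. For the first step, call a threading \emph{tidy} if $J\cup Z$ lies in the interior of a finite disjoint union of smoothly embedded closed $n$-balls. Any threading of $S^n$ is tidy, since the complement of a small ball is a ball.

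For the second step we use the following special case of Gromov's theorem on directed embeddings. See \cite[Theorem 4.4.1]{eliashbergmishachev}, and compare \cite{rourkesanderson}.
\begin{quote}
Let $\Sigma$ be a cooriented embedded hypersurface in a manifold carrying a nowhere vanishing vector field $X$. Let $K\subset\Sigma$ be a compact submanifold of positive codimension. Suppose that $X|_\Sigma$ is homotopic, through nowhere vanishing fields, to the positive normal of $\Sigma$. Then some neighborhood of $K$ in $\Sigma$ is isotopic, through embeddings, to a hypersurface that $X$ crosses transversally and positively.
\end{quote}

\begin{lemma}
\label{lem:surgery}
Suppose that $M$ has a tidy threading and that $M'$ is obtained from $M$ by surgery on a framed $j$-sphere, where $0\le j\le n-2$. Then $M'$ has a tidy threading.
\end{lemma}

\begin{proof}
Move the sphere off the centers of the balls containing $J\cup Z$, and then push it radially out of them. On the complement of the balls there is a nowhere vanishing field $X$ positively tangent to the threads.

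The framing gives a cooriented hypersurface $\Sigma=S^j\times\R^{n-1-j}$ in this complement. Over $S^j$, both $X$ and the positive normal of $\Sigma$ define sections of a bundle with fiber $S^{n-1}$. Since $j\le n-2$, these sections are homotopic. Gromov's theorem applies with $K=S^j$. After an isotopy we may therefore assume that the surgery is performed along $A\times[-\frac12,\frac12]$, where $A=S^j\times D^{n-1-j}$ and the last coordinate runs along the threads.

In the threaded sphere of Lemma~\ref{lem:sphere}, choose an open set $\R^{n-1}\times S^1$ whose threads are the circles $\{a\}\times S^1$. Such a set exists near the core. Embed $A$ in $\R^{n-1}$ in the standard way. By \eqref{eq:surgery} we have $M'\cong M\bowtie_A S^n$, and this manifold is threaded by Lemma~\ref{lem:glue}.

It remains to check tidiness. Let $N\subset M$ be a closed tubular neighborhood of $S^j$ which contains the slit in its interior and misses the old balls. Then
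\[
Y=N\bowtie_A S^n\cong D^{j+1}\times S^{n-1-j}
\]
contains all the new parts of the junction and the core, namely $\partial A$ and those coming from $S^n$.

Consider the following disk in $Y$. It starts on $\partial N$ and runs up along the threads through $S^j\times\{0\}$ until it reaches the slit. It passes through the interior of the slit into $S^n$ and continues a little further along the threads. It is then closed off by the flat $(j+1)$-disk spanning $S^j$ in a slice $\R^{n-1}\times\{\theta\}$. This is a standard disk $D^{j+1}\times\{\mathrm{pt}\}$ of $Y$, and it misses the junction and the core. Removing a thin neighborhood of it from $Y$ leaves a ball $D^{j+1}\times D^{n-1-j}$. After shrinking it slightly and rounding its corners, we add this ball to the old ones.
\end{proof}

\begin{lemma}
\label{lem:bounds}
Every closed connected manifold $M$ of dimension $n\ge3$ that bounds has a threading.
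\end{lemma}

\begin{proof}
Write $M=\partial W$, with $W$ connected, and orientable if $M$ is. Choose a handle decomposition of $W$, ordered by index, with one $0$-handle and no $(n+1)$-handles. Let $M''$ be the boundary of the union of the handles of index at most $n-1$. It is obtained from $S^n$ by surgeries on spheres of dimension at most $n-2$.

Viewed from the other side, $M''$ is obtained from $M$ by surgeries on $0$-spheres. So it is the connected sum of $M$ with several $S^{n-1}$-bundles over $S^1$. If $M$ is orientable, then so is $W$, and these bundles are trivial. If $M$ is not orientable, its connected sums with the twisted and trivial bundles are diffeomorphic. In both cases $M''\cong M\,\#\,k(S^1\times S^{n-1})$ for some $k$, and $k$ surgeries on circles turn $M''$ into $M$. Since $1\le n-2$, Lemmas~\ref{lem:sphere} and~\ref{lem:surgery} complete the proof.
\end{proof}

\section{Construction of a thin cork}
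\label{sec:cork}

We intend to shrink every thread. This cannot be done inside a cork, because there the threads bound disks, and shrinking them would create large positive curvature. Instead we shrink the $S^1$ factor of the core, and let the threads grow again once that circle is short.

Let $g_S$ be the unit round metric on $S^{n-3}$. Let $x$ and $\theta$ be angular coordinates on $S^1$ and $D^2$ respectively.

\begin{lemma}
\label{lem:cork}
There is a constant $C$ with the following property. For every $0<\lambda\le1$, the cork $S^1\times S^{n-3}\times D^2$ has a metric with $\sec\le C$ and $\vol\le C\lambda$, which equals
\[
d\rho^2+\lambda^2d\theta^2+dx^2+g_S
\]
near the boundary, and in which every point is within distance $6$ of the boundary.
\end{lemma}

\begin{proof}
Fix three smooth functions on $[0,6]$:
\begin{itemize}
\item $F_0$ equals $\rho$ near $0$, is positive on $(0,2)$, vanishes on $[2,6]$, and is convex on $[\frac32,6]$;
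\item $G_0$ vanishes on $[0,4]$, is positive on $(4,6]$, equals $1$ on $[5,6]$, and is convex on $[0,\frac92]$;
\item $\chi$ is nonnegative, vanishes near $0$, and equals $1$ on $[1,6]$.
\end{itemize}
Put $F=F_0+\lambda\chi$ and $G=\lambda+(1-\lambda)G_0$. Using polar coordinates $(\rho,\theta)$ on a disk of radius $6$, take the metric
\[
d\rho^2+F(\rho)^2d\theta^2+G(\rho)^2dx^2+g_S .
\]
It is smooth at $\rho=0$ and has the required form for $\rho\ge5$.

For $\rho\le3$ we have $G=\lambda$, and for $\rho\ge3$ we have $F=\lambda$. Thus $FG\le C\lambda$ everywhere, which gives the volume bound. Moreover, on each of these two regions the metric is the product of a surface, a circle and $S^{n-3}$. The surface has curvature $-F''/F$ on the first region and $-G''/G$ on the second.

The quantity $-F''/F$ vanishes near $0$ and is nonpositive on $[\frac32,6]$. In between, $F\ge F_0$ is bounded away from zero and $F''$ is bounded, uniformly in $\lambda$. Similarly, $-G''/G$ is nonpositive on $[0,\frac92]$ and uniformly bounded on $[\frac92,6]$. A product of manifolds with $\sec\le C$, where $C\ge0$, again has $\sec\le C$.
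\end{proof}

\section{Assembling the metric}
\label{sec:final}

We need a metric in the directions across the threads. A \emph{transverse metric} assigns to each thread $\Gamma$, and each chart $f$ around it, a germ at $f(\Gamma)$ of a Riemannian metric on $\R^{n-1}$. These germs must correspond under changes of chart, and a representative of the germ at $\Gamma$ must also give the germs at all nearby threads. Pulling back by the charts, we regard a transverse metric as a smooth semidefinite tensor on $M\setminus Z$.

The next lemma, proved in Appendix~\ref{app:metric}, is the reason for condition (T4).

\begin{lemma}
\label{lem:transverse}
Every threading has a transverse metric $g$ with the following properties.
\begin{itemize}
\item For each thread $\Gamma$ with branches $H_1,\dots,H_k$, there are coordinates $(y_1,\dots,y_k,u)$ near $f(\Gamma)$ in which $H_i=\{y_i=0\}$ and
\begin{equation}
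\label{eq:split}
g=dy_1^2+\dots+dy_k^2+g'(u).
\end{equation}
\item Near the core, $g=d\rho^2+dx^2+g_S$, where $\rho=|w|$.
\end{itemize}
\end{lemma}

\begin{theorem}
\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\ge3$ that bounds. There is a constant $C$ such that, for every $0<\lambda\le1$, $M$ has a smooth Riemannian metric with
\[
\sec\le1,\qquad\diam\le C,\qquad\vol\le C\lambda .
\]
In particular, every sphere of dimension at least $3$ has metrics with $\sec\le 1$ and arbitrarily small volume.
\end{theorem}

\begin{proof}
Thread $M$ by Lemma~\ref{lem:bounds}, and take $g$ from Lemma~\ref{lem:transverse}. It suffices to obtain $\sec\le C$ with $C$ independent of $\lambda$, since we may then rescale.

We first adapt the coordinates near $J$ to $g$. Denote the coordinates of (T2) by $(z_0,w_0)$. Near a point of $J$, let $y$ be the signed distance to the corresponding branch. Let $z$ be the nearest point projection to that branch, which we identify locally with $J$. Neither depends on the chart, so both are defined on a neighborhood of $J$ in $M$. By \eqref{eq:split},
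\[
g=g_J(z)+dy^2
\]
for some metric $g_J$ on $J$. With the right choice of sign, $y=\kappa\re w_0^2$, where $\kappa$ is a smooth positive function of $(z_0,\re w_0^2)$. Put $w=\sqrt\kappa\,w_0$. Since $z=z_0+O(|w_0|^2)$, the pair $(z,w)$ gives coordinates near $J$. In them $y=\re w^2$, and $s=\im w^2$ increases along the threads.

Using a partition of unity, choose a $1$-form $\omega$ on $M\setminus(J\cup Z)$ that is positive on the threads. We arrange that $\omega=ds$ on a neighborhood $\{|y|,|s|\le c\}$ of $J$, and that $\omega=d\theta$ on a neighborhood $\{\rho\le c\}$ of $Z$, where $\theta=\arg w$. Here $c$ is small enough that the two neighborhoods are disjoint and the formulas for $g$ hold on them. Let $K$ be the closure of their complement, and set
\[
g_\lambda=g+\lambda^2\omega^2 .
\]
This is a Riemannian metric on $M\setminus(J\cup Z)$, with volume form $\lambda$ times that of $g_1$. We examine it on each of the three parts of $M$.

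\emph{The thin part.} We claim that the curvature of $g_\lambda$ on the compact set $K$ is bounded independently of $\lambda$. Locally, pull back by a chart an orthonormal coframe $e^1,\dots,e^{n-1}$ for $g$, along with its connection forms $\alpha^i_j$. Write
\[
d\omega=\sum_i k_i\,e^i\wedge\omega+\frac12\sum_{i,j}b_{ij}\,e^i\wedge e^j,\qquad b_{ij}=-b_{ji}.
\]
Adding $e^0=\lambda\omega$ gives an orthonormal coframe for $g_\lambda$, whose connection forms are
\[
\beta^0_j=\lambda\Big(k_j\,\omega+\frac12\sum_l b_{jl}\,e^l\Big),
\qquad
\beta^i_j=\alpha^i_j-\frac{\lambda^2}{2}\,b_{ij}\,\omega .
\]
So the curvature forms are the pulled back curvature forms of $g$, plus positive powers of $\lambda$ times $2$-forms independent of $\lambda$. The first terms involve only $e^1,\dots,e^{n-1}$, so they are bounded. A fixed $2$-form has $g_\lambda$-norm $O(1/\lambda)$, since each of its terms contains $\omega=e^0/\lambda$ at most once. This proves the claim.

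\emph{The junction.} Near $J$ we have $g_\lambda=g_J+dy^2+\lambda^2ds^2$. The map $w\mapsto(y,s)$ is a branched double cover, so this is the product of $(J,g_J)$ with a flat cone of angle $4\pi$. The neighborhood contains the disk of radius $a=\lambda c/2$ about the cone point, on which the cone metric is $dr^2+4r^2d\varphi^2$. Replace this disk by
\[
dr^2+R(r)^2d\varphi^2,\qquad 0\le r\le\tfrac54a,
\]
where $R$ is a smooth convex function that agrees with $\max\{r,\,2(r-\frac a4)\}$ away from the corner at $r=a/2$. The new disk is smooth at its center and is isometric to the old one near its boundary. It has curvature $-R''/R\le0$ and area $O(\lambda^2)$. The manifold is unchanged, and on this part the sectional curvature is at most $\max\{0,\sup\sec g_J\}$.

\emph{The corks.} Near $Z$ we have $g_\lambda=d\rho^2+\lambda^2d\theta^2+dx^2+g_S$. Replace each component of $\{\rho\le c/2\}$ by the cork of Lemma~\ref{lem:cork}, which has the same product metric near its boundary.

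The result is a smooth metric on $M$ with $\sec\le C$ and $\vol\le C\lambda$. Finally, $K$ is connected, $g_\lambda\le g_1$ on $K$, and every point of $M$ is within bounded distance of $K$. So the diameter is bounded as well.
\end{proof}

\begin{remark}
If $\sec\le1$, an embedded geodesic ball of radius $r\le\pi$ has at least the volume of a ball of radius $r$ in the unit sphere. The injectivity radius of our metrics therefore tends to zero uniformly over all points. In particular, the Pestov--Ionin theorem has no intrinsic analogue on $S^n$ for any $n\ge3$, even with a smaller radius.
\end{remark}

\begin{remark}
\label{rem:limit}
Metrics of this kind cannot handle every manifold. Their Pontryagin forms are bounded on $K$, which has volume $O(\lambda)$. Elsewhere the metric locally splits off a surface, so the Pontryagin forms of top degree vanish. Hence an orientable threaded manifold has vanishing Pontryagin numbers. We do not know whether $\mathbb{CP}^2$ has metrics with $\sec\le1$ and arbitrarily small volume.
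\end{remark}

\appendix
\section{Appendix}

\subsection{General position of the slit}
\label{app:generic}

We finish the proof of Lemma~\ref{lem:glue}. Let $L\subset\hat A$ be a compact two-sided collar of $\partial A$, and let $\psi$ be the collar coordinate, negative on the side of $A$.

Each point of $L$ lies in a disk in $\hat A$ on which some chart of $M_1$ is injective. Such a disk meets each thread of $M_1$ at most once. Choose smooth functions $\psi_1,\dots,\psi_m\ge0$, each supported in one of these disks, with no common zero on $L$. For small $t\in\R^m$, the zero set in $L$ of $\psi_t=\psi+\sum_l t_l\psi_l$ bounds a small perturbation $A_t$ of $A$.

Fix a chart $f$ of $M_1$, local inverses $\sigma_1,\dots,\sigma_r$ of the restriction of $f$ to the interior of $L$, and an intersection $S\subset\R^{n-1}$ of branches of a thread. By (T4) for $M_1$, $S$ is a submanifold. If no branches are chosen, $S$ is an open set. Consider
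\[
\Psi(v,t)=\big(\psi_t(\sigma_1(v)),\dots,\psi_t(\sigma_r(v))\big),\qquad v\in S .
\]
Suppose that the $\sigma_j(v)$ are distinct points of one thread. For each $j$, some $\psi_l$ is positive at $\sigma_j(v)$, and this $\psi_l$ vanishes at the other $r-1$ points. So $\partial\Psi/\partial t$ is surjective at $v$.

By the parametric transversality theorem, for almost every $t$ the map $\Psi(\cdot,t)$ has $0$ as a regular value on the open subset of $S$ where $\partial\Psi/\partial t$ is surjective. This says that the normals of the $r$ new branches are independent of each other and of the normals of the old branches defining $S$. Countably many choices of $f$, $\sigma_j$ and $S$ account for all threads. Hence (T4) holds for almost every small $t$. \qed

\subsection{Proof of Lemma~\ref{lem:transverse}}
\label{app:metric}

Transverse functions and transverse connections are defined in the same way as transverse metrics. If $f\colon U\to V$ is a chart and $\phi$ has compact support in $V$, then $\phi\circ f$ extends by zero to a transverse function, because $f$ is proper. Small charts form a basis of neighborhoods of each thread. So there are partitions of unity by transverse functions, and we can patch transverse metrics or connections as on a manifold. In particular, there is a transverse metric $g$ of the required form near the core.

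Call a metric \emph{split} at a thread if it has the form \eqref{eq:split} there. The branches of a thread near $\Gamma$ are among those of $\Gamma$. Hence a metric that is split at $\Gamma$ is split at all nearby threads, and the union $P_k$ of the threads of depth at least $k\ge1$ is compact. By (T4), $P_n$ is empty. We argue by downward induction: assuming that $g$ is split along $P_{k+1}$, we modify it near $P_k$ so that it is split along $P_k$.

Choose a torsion-free transverse connection $\nabla$ for which all branches are totally geodesic, and which is the Levi-Civita connection of $g$ near $P_{k+1}$. Near $P_{k+1}$, the Levi-Civita connection makes the branches totally geodesic by \eqref{eq:split}. Near any other thread, we can use the flat connection of coordinates in which the branches are coordinate hyperplanes. The condition is preserved by convex combinations, so these connections can be patched.

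Let $\Gamma$ have depth exactly $k$, and let $S=H_1\cap\dots\cap H_k$. Along $S$, let $\nu_i$ be the $g$-unit vector field that is orthogonal to $S$ and tangent to every $H_l$ with $l\ne i$. It is unique up to sign. The map
\[
(y,u)\mapsto\exp^\nabla_u\Big(\sum_i y_i\nu_i\Big),\qquad u\in S,
\]
gives coordinates near $f(\Gamma)$. Since $H_i$ is totally geodesic, $H_i=\{y_i=0\}$ in these coordinates. Define
\[
g^*=dy_1^2+\dots+dy_k^2+g|_S .
\]
This germ is split at $\Gamma$. It does not depend on the chart, on the signs of the $\nu_i$, or on the order of the branches. Nearby threads of depth $k$ lie over $S$ and receive germs of the same metric. If $\Gamma$ is close to $P_{k+1}$, then $g$ is already split and $\nabla$ is its Levi-Civita connection, so $g^*=g$.

Put $g^*=g$ at the threads of $P_{k+1}$. Each thread of $P_k$ now has a small chart $U_\alpha$, carrying a metric $g_\alpha$ whose germ is $g^*$ at every thread of $P_k\cap U_\alpha$. Cover $P_k$ by finitely many of these charts, disjoint from a neighborhood of the core. Choose transverse functions $\phi_\alpha\ge0$ supported in $U_\alpha$, whose sum is at most $1$ and equals $1$ near $P_k$. Then
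\[
\sum_\alpha\phi_\alpha g_\alpha+\Big(1-\sum_\alpha\phi_\alpha\Big)g
\]
is a transverse metric. It has germ $g^*$ at every thread of $P_k$ and equals $g$ near the core. This completes the induction step. At threads of depth $0$ there is nothing to prove, so the case $k=1$ gives the lemma. \qed

\end{document}
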